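\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Range}{Range}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}

\title{Phase retrieval with structured sensing vectors:\\ uniqueness from $2n$ measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask when $m$ given sensing vectors determine almost every signal of $\C^n$ from its phaseless measurements. Under a connectivity assumption, we give an explicit necessary and sufficient condition, which involves no randomness in the sensing vectors. The condition also implies the local linear convergence of alternating projections. We deduce that almost every complex square image, in any dimension $d\geq2$, is determined by its Fourier modulus if and only if the oversampling ratio exceeds $2$. This threshold was predicted by Miao, Sayre and Chapman; the classical theorem of Hayes needs a ratio close to $2^d$. We also prove the uniqueness conjecture of Bendory and Edidin for crystallographic phase retrieval in groups of prime order, for real and for complex signals. For complex signals, we prove it in all finite abelian groups, away from nearly periodic supports.
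\end{abstract}

\section{Introduction}

In \emph{phase retrieval}, a signal $x_0\in\C^n$ is observed only through the moduli
\[
b_i=|a_i^*x_0|,\qquad i=1,\dots,m.
\]
The classical method of alternating projections \cite{gs} looks for $x_0$ by intersecting a linear space with a product of circles. Waldspurger \cite{wald} proved that, after a suitable initialization, it succeeds with $m=O(n)$ independent Gaussian sensing vectors, and asked for results in more realistic settings.

For the sensing vectors of diffraction experiments, a more basic question comes first: do the two sets meet only at the solution? Up to a global phase, a signal has $2n-1$ real parameters, so one hopes that $2n$ measurements determine almost every signal. This is true for generic sensing vectors \cite{bce}. But the rows of a Fourier matrix are not generic, and the count can be wrong: a typical signal supported on an interval has exponentially many competitors, however finely its Fourier modulus is sampled \cite{bbe}. There are two well-known predictions about the cases where the count is right.

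The first concerns images of size $N^d$, whose Fourier modulus is sampled on a grid of size $M^d$. For $d\geq2$, almost every image is determined when $M\geq2N-1$ \cite{bs,hayes}. The \emph{oversampling ratio} $(M/N)^d$ is then about $4$ in dimension two, and $8$ in dimension three. Miao, Sayre and Chapman \cite{msc} argued, by counting equations and with numerical support, that any ratio above $2$ should be enough. The classical proof does not extend to this range, because it factors the autocorrelation polynomial, which is now aliased.

\begin{thm*}[See Corollary \ref{cor:cube}]
Let $d\geq2$ and $2\leq N<M$. Almost every complex image of size $N^d$ is determined, up to the trivial ambiguities, by its Fourier modulus on the grid of size $M^d$ if and only if $M^d>2N^d$.
\end{thm*}

The second prediction concerns crystallography. The signal is periodic, and its support $S$ is small but unknown. Bendory and Edidin \cite{be} conjectured that a generic signal supported on $S$ is determined, among all equally sparse signals, as soon as $S$ has more than $|S|$ differences, counted up to sign. This allows densities up to $1/2$.

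\begin{thm*}[See Theorems \ref{thm:fourier} and \ref{thm:prime}, and Corollary \ref{cor:random}]
The conjecture holds in groups of prime order, for real and for complex signals. For complex signals, it holds in any finite abelian group under explicit conditions which say that $S$ is not nearly periodic. Random supports of any fixed density below $1/2$ satisfy these conditions with high probability.
\end{thm*}

The statements about complex signals are instances of our main result, which applies to arbitrary sensing vectors. Let $r(I)$ be the rank of $(a_i)_{i\in I}$.

\begin{thm*}[See Theorem \ref{thm:main}]
Let $n\geq3$, and let the family $(a_i)$ be $3$-connected. Almost every signal is determined up to the trivial ambiguities if and only if
\begin{itemize}
\item[(P)] $\sum_{I\in\pi}(2r(I)-1)\geq2n$ for every partition $\pi$ of $\{1,\dots,m\}$ into at least two non-empty sets, and
\item[(R)] the matrices $a_ia_i^*$ span a space of dimension at least $2n$.
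\end{itemize}
\end{thm*}

For real signals and real sensing vectors, the analogous question was answered in \cite{fmnw}. In the complex case, the results known to us concern either generic sensing vectors \cite{bce,conca} or particular constructions. In crystallography, they require supports with few repeated differences, hence of vanishing density \cite{gr}, or replace the pixel basis by a generic one \cite{es}.

The closest earlier work is in rigidity theory. When the $a_i^*$ are the rows of the incidence matrix of a graph, phase retrieval is the recovery of points in the plane from edge lengths, and Theorem \ref{thm:main} becomes the theorem of Jackson and Jord\'an \cite{jj}. Their proof is an induction on graphs, which has no evident counterpart for a general matrix. We borrow other tools from that field: the rank formula of Lov\'asz and Yemini \cite{ly} (see \cite{bern} for products of linear spaces), the stress matrices of Connelly \cite{connelly}, the flatness and degree arguments of Gortler, Healy and Thurston \cite{ght}, and the comparison of measurement varieties of \cite{gtt}. Our main new step is to determine the kernel of a generic stress matrix, by differentiating it as the stress varies (Lemmas \ref{lem:uniform} and \ref{lem:curve}). Real signals need a different argument, based on a reduction modulo $p$.

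Section \ref{s:setup} defines the problem and linearizes it. Section \ref{s:main} proves the main result, and Section \ref{s:fourier} applies it to Fourier measurements. The appendices contain the technical lemmas and the proof for real signals.

We only consider noiseless measurements. We claim nothing about the global convergence of algorithms, or about the size of stability constants (for which see \cite{begm,zz}). Real signals form a null set in $\C^n$, and we only treat them in groups of prime order. In particular, we leave the oversampling prediction open for real images.

\subsection{Notations}

Products, quotients and moduli of vectors are taken coordinatewise. We set $\scal uv=\sum u_iv_i$, \emph{without} conjugation, and $\perp$ refers to this bilinear form. For subspaces $U,U'$ of $\C^m$, $UU'$ is the span of the products $uu'$.

For $I\subset\{1,\dots,m\}$, we denote by $U|_I$ the projection of $U$ onto $\C^I$, by $r_U(I)$ its dimension, and by $U(I)$ the space of vectors of $U$ supported in $I$. We set
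\[
\lambda_U(I)=r_U(I)+r_U(I^c)-\dim U=r_U(I)-\dim U(I).
\]
This function is symmetric and submodular, and $\lambda_{U^\perp}=\lambda_U$. We say that $U$ \emph{splits along $I$} if $\lambda_U(I)=0$, that is, if $1_IU\subset U$. The minimal non-empty such sets form a partition; they are the \emph{components} of $U$. If there is only one, $U$ is \emph{connected}. If $U$ is connected and $tU\subset U$, the vector $t$ is constant, since $U$ splits along its level sets.

A \emph{circuit} of $U$ is a minimal set $C$ such that $r_U(C)<|C|$. The space $U$ splits along $I$ if and only if no circuit meets both $I$ and $I^c$. It has \emph{full support} if it contains a vector with no zero entry, and it is \emph{uniform} if $r_U(I)=\min(|I|,\dim U)$ for all $I$.

A property holds at a \emph{generic} point of an irreducible variety if it holds outside a proper algebraic subset. If it holds for generic $(y,y')\in U\times\overline U$, it holds at $(y,\bar y)$ for almost every $y\in U$.

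\section{Problem setup\label{s:setup}}

\subsection{Phase retrieval problem}

Let $A$ be the matrix with rows $a_1^*,\dots,a_m^*$. We assume that it has rank $n$ and no zero row. We set
\[
L=\Range(A),\qquad L'=\overline L,
\]
and identify a signal $x$ with $y=Ax\in L$. Then $r=r_L=r_{L'}$, and Condition (R) reads $\dim LL'\geq2n$.

We call $A$ \emph{$3$-connected} if $m\geq4$ and
\[
r(I)+r(I^c)\geq n+2\qquad\text{whenever }|I|\geq2\text{ and }|I^c|\geq2.
\]
In this case, $L$ is connected, and no two rows are proportional.

The global phase of $y$ can never be recovered. A second ambiguity appears when $A$ is \emph{self-conjugate}, by which we mean that $\overline L=DL$ for an invertible diagonal matrix $D$. If $L$ is connected, $D$ is unique up to a scalar. As $L=\overline DDL$, it can be chosen unitary. The vector $\overline{Dy}\in L$ then has the same modulus as $y$; we call it the \emph{twin} of $y$. Replacing $L$ by $D^{1/2}L$, which changes no modulus, we can in this case assume that $L=\overline L$, and that the twin is $\bar y$.

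We say that $y$ is \emph{determined} if every $z\in L$ with $|z|=|y|$ is equal, up to a global phase, to $y$ or, when $A$ is self-conjugate, to its twin.

\subsection{Linearization and alternating projections}

Let $U,U'$ have full support. The differential of $(u,u')\mapsto uu'$ has range
\[
T(u,u')=uU'+u'U.
\]
Its kernel contains $(u,-u')$. Let $O(U,U')$ be the Zariski open set of pairs with no zero entry for which $\dim T(u,u')|_I$ is maximal for every $I$. The components of $T(u,u')$ are the same for all these pairs.

The first part of the next lemma is a form of the rank formula of \cite{ly,bern}. The second is a case of Kneser's theorem for codes \cite{mz}.

\begin{lem}\label{lem:rank}
Let $(u,u')\in O(U,U')$ and $T=T(u,u')$.
\begin{itemize}
\item[(i)] If $T$ is connected, then $\dim T=\dim U+\dim U'-1$.
\item[(ii)] If $UU'$ is connected, then $\dim UU'\geq\dim U+\dim U'-1$.
\item[(iii)] For $(U,U')=(L,L')$, $T$ is connected if and only if \textup{(P)} holds.
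\end{itemize}
\end{lem}

\begin{proof}
(i) Let $(h,h')\in U\times U'$ satisfy $hu'=uh'$, and set $t=h/u=h'/u'$. We must show that $t$ is constant. Since $\dim T$ is locally constant, any $\omega\in T^\perp$ extends to a holomorphic family $\omega(v,v')\in T(v,v')^\perp$ near $(u,u')$. We differentiate the identity $\scal{\omega(v,v')}{hv'-vh'}=0$ at $(u,u')$, where its second factor vanishes. This gives $\omega\perp hU'+h'U=tT$. So $tT\subset T$, and $t$ is constant.

(ii) The spaces $T(u,u')$, for $(u,u')\in O(U,U')$, span $UU'$. If they split along $I$, so does $UU'$. Hence $T$ is connected, and (i) applies.

(iii) We always have $r_T(I)\leq2r(I)-1$ for $I\neq\emptyset$. If $T$ is connected and $\pi$ has at least two parts, then $\sum_{I\in\pi}r_T(I)>\dim T=2n-1$, which gives (P). Otherwise, let $\pi$ be the partition into components. By (i), applied to the restrictions, $\sum_{I\in\pi}(2r(I)-1)=\dim T\leq2n-1$.
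\end{proof}

The differential of the real map $y\mapsto|y|^2$ has complexification $(h,h')\mapsto h\bar y+yh'$, so its rank is $\dim T(y,\bar y)$. The usual transversality argument (see \cite{cfl}) then gives the following.

\begin{prop}\label{prop:ap}
Assume \textup{(P)}. For almost every $y_0\in L$, there exist $\epsilon>0$ and $\delta<1$ with the following property. Set $\dist(y)=\inf_\phi\|y-e^{i\phi}y_0\|$. For any $y\in L$ with $\dist(y)\leq\epsilon$, one step of alternating projections satisfies
\[
\dist\Big(AA^\dag\big(|y_0|\,y/|y|\big)\Big)\leq\delta\dist(y).
\]
\end{prop}

\begin{proof}
For almost every $y_0$, no entry vanishes, and the kernel of $h\mapsto\mathrm{Re}(\bar y_0h)$ on $L$ is $i\R y_0$. Set $u=y_0/|y_0|$. The iteration fixes $y_0$, with derivative $h\mapsto AA^\dag(iu\,\mathrm{Im}(\bar uh))$, and $AA^\dag$ is an orthogonal projection. On the real hyperplane $\{h\in L:\mathrm{Im}(y_0^*h)=0\}$, we have $\|\mathrm{Im}(\bar uh)\|<\|h\|$ for $h\neq0$, so the derivative has norm less than $1$ there. After a change of global phase, $y=y_0+h$, with $h$ in this hyperplane and $\|h\|=\dist(y)$. Taylor's formula concludes.
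\end{proof}

\section{Uniqueness for arbitrary sensing vectors\label{s:main}}

\subsection{Known measurement matrix}

\begin{thm}\label{thm:main}
Let $n\geq3$, and let $A$ be $3$-connected. If \textup{(P)} and \textup{(R)} hold, almost every signal is determined. If one of them fails, almost no signal is determined.
\end{thm}

\begin{proof}
Let $O=O(L,L')$, and let $T=T(y,y')$ for $(y,y')\in O$. If $\dim T<2n-1$, then (P) fails by Lemma \ref{lem:rank}. By the constant rank theorem, almost every $y$ then lies on a surface of signals with the same modulus, so it is not determined. From now on, we assume that
\begin{equation}\label{eq:rigid}
\dim T=2n-1.
\end{equation}

Let $V$ be the Zariski closure of $\{yy':y\in L,\ y'\in L'\}$. It is an irreducible cone, whose generic tangent space is $T$. To any $\omega\in\C^m$, we associate the bilinear form
\[
B_\omega(y,y')=\scal{\omega}{yy'},\qquad(y,y')\in L\times L'.
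\]
Its kernels $X_\omega\subset L$ and $X'_\omega\subset L'$ have the same dimension, and
\begin{equation}\label{eq:stress}
\omega\perp T(y,y')\iff(y,y')\in X_\omega\times X'_\omega.
\end{equation}
In rigidity theory, such an $\omega$ is called a stress of $(y,y')$. Consider the vector bundle
\[
\mathcal E=\{(y,y',\omega):(y,y')\in O,\ \omega\perp T(y,y')\},
\]
and let $V^*$ be the closure of its projection onto the last factor. This irreducible variety is the closure of the union of the normal spaces of $V$ at smooth points, so it only depends on $V$. For generic $\omega\in V^*$, we write
\[
X=X_\omega,\qquad X'=X'_\omega,\qquad k=\dim X,\qquad W=XX'.
\]

We use four lemmas, proved in Appendix \ref{s:lemmas}. Their only standing assumptions are that $n\geq3$, that $L$ is connected, and Equation \eqref{eq:rigid}. The first two adapt \cite{connelly,ght}, and reduce the problem to the computation of $k$.

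\begin{lem}\label{lem:contact}
The space $W$ is the normal space of $V^*$ at $\omega$, and has dimension $2k-1$. It is equal to $yX'+y'X$ for every $(y,y')$ in the non-empty set $(X\times X')\cap O$. It is connected if and only if $T$ is.
\end{lem}

\begin{lem}\label{lem:criterion}
If $k=1$, or if $k=2$ and $A$ is self-conjugate, almost every signal is determined. In all other cases, almost no signal is determined.
\end{lem}

The product of two spaces of dimension $k$ rarely has dimension as small as $2k-1$. The basic example is that of polynomials in one variable. The next two lemmas show that $X$ must be of this kind and that, for $k\geq3$, so must $L$.

\begin{lem}\label{lem:uniform}
If $A$ is $3$-connected and $W$ is connected, then $W$ is uniform.
\end{lem}

\begin{lem}\label{lem:curve}
Assume that $W$ is uniform, $k\geq2$ and $m\geq2k+1$. Then $A$ is self-conjugate. If $k\geq3$, we also have $\dim LL'\leq2n-1$.
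\end{lem}

Assume (P) and (R). By Lemmas \ref{lem:rank}, \ref{lem:contact} and \ref{lem:uniform}, $W$ is uniform. If $k=n$, then $LL'=W$ has dimension $2n-1$, which contradicts (R). So $k<n$, and $m\geq2n\geq2k+2$. By Lemma \ref{lem:curve} and (R), either $k=1$, or $k=2$ and $A$ is self-conjugate. By Lemma \ref{lem:criterion}, almost every signal is determined.

Conversely, assume that the determined signals have positive measure. Then one of these two cases occurs. If (R) failed, we would have $T=LL'$, hence $B_\omega=0$ and $k=n\geq3$. So (R) holds. If $k=1$, then $W=\C yy'$ is connected. In the other case, we may assume $L=L'$. For a generic point $(y,y',\omega)$ of $\mathcal E$, we then have $W=\Span(y^2,yy',y'^2)$. The entries of $y'/y$ are distinct, because no two rows are proportional. So $W$ is uniform of dimension $3<m$, hence connected. In both cases $T$ is connected, which is (P).
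\end{proof}

\begin{cor}
Let $n\geq3$ and $m\geq2n$, and assume that any $n$ sensing vectors are linearly independent. Almost every signal is determined if and only if \textup{(R)} holds.
\end{cor}

\begin{proof}
Here $r(I)=\min(|I|,n)$, so $A$ is $3$-connected. Since $2r(I)-1\geq\min(|I|,2n-1)$ for $I\neq\emptyset$, Condition (P) holds.
\end{proof}

\subsection{Unknown measurement matrix}

When the support of the signal is unknown, competitors can come from other subspaces. To exclude them, we use a theorem on principal minors.

\begin{thm}[Loewy \cite{loewy}]\label{thm:loewy}
Let $m\geq4$, and let $\Pi$ be an irreducible $m\times m$ matrix whose block $\Pi_{I,I^c}$ has rank at least $2$ whenever $|I|,|I^c|\geq2$. Any matrix with the same principal minors as $\Pi$ is equal to $D\Pi D^{-1}$ or $D\Pi^TD^{-1}$, for an invertible diagonal matrix $D$.
\end{thm}

\begin{thm}\label{thm:other}
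Let $n\geq3$, and let $A$ be $3$-connected and satisfy \textup{(P)} and \textup{(R)}. Let $K\subset\C^m$ be a subspace of dimension $n$. Assume that, for all $y$ in a subset of $L$ of positive measure, there exists $z\in K$ with $|z|=|y|$. Then $K=DL$ or $K=D\overline L$, for an invertible diagonal matrix $D$.
\end{thm}

\begin{proof}
Let $V_K$ be the variety associated with $K$. The assumption implies $V\subset V_K$. As $V_K$ is irreducible, of dimension at most $2n-1$, the two are equal. So $K$ has full support, satisfies Equation \eqref{eq:rigid}, and is connected (otherwise $T$ would split). By Lemma \ref{lem:contact}, $K$ and $L$ have the same $V^*$, $k$ and $W$. We have seen that $W$ is uniform and $k\leq2$.

Assume $k=1$, so that $V^*$ is a hypersurface. We may take the columns of $A$ orthonormal, and set
\[
f_L(\omega)=\det(A^*\Diag(\omega)A)=\sum_{|I|=n}|\det A_I|^2\prod_{i\in I}\omega_i,
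\]
where $A_I$ consists of the rows indexed by $I$. This polynomial is irreducible. Indeed, two factors would be homogeneous, in disjoint sets of variables, and $L$ would split along these sets. Both $f_L$ and the corresponding $f_K$ vanish on $V^*$, have degree $n$, and equal $1$ at $(1,\dots,1)$. Hence $f_K=f_L$.

Let $\Pi=AA^*$ be the orthogonal projection onto $L$. As $f_L(1+\omega)=\det(\mathrm{Id}+\Diag(\omega)\Pi)$, the projections onto $L$ and $K$ have the same principal minors. The rank of $\Pi_{I,I^c}=A_IA_{I^c}^*$ is the number of eigenvalues of $A_I^*A_I$ other than $0$ and $1$, which is $\lambda_L(I)$. So Theorem \ref{thm:loewy} applies, and we conclude by taking ranges.

Assume $k=2$. By Lemma \ref{lem:curve}, both spaces are self-conjugate. After multiplying each by a unitary diagonal matrix, which does not change $V$, we have $L=\overline L$ and $K=\overline K$. Then $W=XX=X_KX_K$, where $X_K\subset K$ is the kernel associated with $K$. The squares of the elements of $X$ form a smooth conic in the plane $\PP W$. It is tangent to the $m\geq5$ lines $\{w_i=0\}$, which are distinct since $W$ is uniform. The same holds for $X_K$, so the two conics coincide. Therefore, a generic $y\in L$ satisfies $y^2=z^2$ for some $z\in K$. So $L$ is contained in the union of the spaces $\eta K$, $\eta\in\{\pm1\}^m$, and is equal to one of them.
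\end{proof}

\section{Fourier measurements\label{s:fourier}}

\subsection{General supports}

Let $G$ be a finite abelian group of order $m$, and let $S\subset G$ have $n$ elements. We view $\C^S$ as the space of functions on $G$ supported in $S$. The measurements are the moduli of
\[
\hat x(\chi)=\sum_{s\in S}x(s)\chi(s),\qquad\chi\in\widehat G.
\]
The \emph{trivial ambiguities} are generated by global phases, translations, and the map $x(g)\mapsto\overline{x(-g)}$. We say that a coset is \emph{cut} by $S$ if it meets both $S$ and its complement.

\begin{thm}\label{thm:fourier}
Let $3\leq n\leq m-2$. Assume that every subgroup other than $\{0\}$ and $G$ has at least two cosets cut by $S$. If
\begin{equation}\label{eq:kneser}
|S-S|\geq2|S|\quad\text{and}\quad|S+H|\geq|S|+\tfrac12|H|\ \text{ for all subgroups }H\neq\{0\},
\end{equation}
then almost every $x\in\C^S$ is determined by $|\hat x|$, up to the trivial ambiguities, among all signals on $G$ with at most $n$ non-zero entries. Moreover, alternating projections with support $S$ converge locally at a linear rate.

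If \eqref{eq:kneser} fails, almost every $x\in\C^S$ has a non-trivial competitor in $\C^S$.
\end{thm}

\begin{proof}
Let $L=L_S$ be the Fourier transform of $\C^S$. It is invariant under the translations of $\widehat G$. A partition of $\widehat G$ which is invariant under translations consists of the $|H|$ cosets of the annihilator of a subgroup $H\subset G$. If $I$ is such a coset, $r(I)$ is the number of cosets of $H$ which meet $S$, and $\dim L(I)$ is the number of those contained in $S$. Thus
\begin{equation}\label{eq:cosets}
r(I)=\frac{|S+H|}{|H|},\qquad\lambda_L(I)=\text{number of cosets of $H$ cut by $S$}.
\end{equation}

Let us show that the matrix is $3$-connected. The components of $L$ form an invariant partition, so $L$ is connected, by \eqref{eq:cosets}. Suppose that some $I$ satisfies $|I|,|I^c|\geq2$ and $\lambda_L(I)=1$. We take it of minimal size, so $|I|\leq m/2$.

If $|I|=2$, then $I$ has rank one in $L$ or in $L^\perp$. These two spaces are invariant, connected, and of dimension at least $2$. The maximal set of rank one containing $I$ is therefore a coset of a non-trivial proper subgroup, with $\lambda_L\leq1$. This contradicts \eqref{eq:cosets}.

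If $|I|\geq3$, suppose that a translate $I'\neq I$ meets $I$. By symmetry and submodularity,
\[
\lambda_L(I\cap I')+\lambda_L(I\cup I')\leq2,\qquad\lambda_L(I\setminus I')+\lambda_L(I'\setminus I)\leq2.
\]
The four sets are non-empty and proper, so each term equals $1$. One of $I\cap I'$ and $I\setminus I'$ has at least two elements, which contradicts minimality. So the translates of $I$ form a partition, and this again contradicts \eqref{eq:cosets}.

As $LL'=L_{S-S}$, Condition (R) is the first inequality in \eqref{eq:kneser}. By the proof of Lemma \ref{lem:rank}(iii), if (P) fails, it fails for the partition into components of $T$, which is invariant. So, by \eqref{eq:cosets}, (P) is equivalent to $2|S+H|-|H|\geq2n$ for all $H\neq\{0\}$. This is the second inequality.

We now apply Proposition \ref{prop:ap}, Theorem \ref{thm:main}, and Theorem \ref{thm:other} for each of the finitely many supports $S'$ of size $n$. It remains to identify the ambiguities. If $L_{S'}=DL_S$, then $D$ is the convolution by a function $h$, and $g+S=S'$ for every $g$ in the support of $h$. As $L$ is connected, $S$ has no non-zero period, so $h$ is supported on one point, and $D$ is a multiple of a translation. Since $\overline{L_S}=L_{-S}$, the only supports which can carry competitors are the sets $g\pm S$, and a trivial ambiguity brings them back to $S$. For the same reason, the trivial ambiguities which preserve $\C^S$ are exactly the global phases and, when it exists, the twin.
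\end{proof}

Some condition on subgroups is unavoidable. If $S$ is a union of cosets of $H\neq\{0\}$, then $L$ splits into $|H|$ pieces whose phases can be changed independently, however large $S-S$ is.

\subsection{Oversampling}

\begin{cor}\label{cor:cube}
Let $d\geq2$, $2\leq N<M$, $G=\Z_M^d$ and $S=\{0,\dots,N-1\}^d$. If $M^d>2N^d$, the first conclusion of Theorem \ref{thm:fourier} holds. Otherwise, the second one holds.
\end{cor}

\begin{proof}
Let $e_1,\dots,e_d$ be the standard generators of $G$. Let $H\neq\{0\}$ have at most one coset cut by $S$, and take $g\in H$ with $g_l\neq0$. Some $a\in\{0,\dots,N-1\}$ is moved out of this interval by $g_l$. So the slice $\{s\in S:s_l=a\}$ lies in the cut coset, and $e_i\in H$ for all $i\neq l$. The same argument with $g=e_i$ gives $e_l\in H$. Hence $H=G$, and Theorem \ref{thm:fourier} applies.

The equality $M^d=2N^d$ is impossible, and \eqref{eq:kneser} fails when $M^d<2N^d$. Assume $M^d>2N^d$. Then $|S-S|=\min(M,2N-1)^d\geq2N^d$.

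Suppose that $|S+H|-|S|<|H|/2$ for some $H\neq\{0\}$. Then any coset $c$ which meets $S$ has more than half of its points in $S$. Let $j\geq1$ be the number of coordinates which do not vanish identically on $H$, and let $l$ be one of them. At most half of the points of $c$ have $l$-th coordinate $N-1$, so $c+e_l$ also meets $S$. Thus $|S+H|=M^jN^{d-j}$, while $|H|\leq M^j$. We obtain a contradiction:
\[
\frac{|S+H|-|S|}{|H|}\geq\Big(1-\frac{N^j}{M^j}\Big)N^{d-j}\geq(1-2^{-j/d})\,2^{d-j}\geq\frac{j}{2d}\,2^{d-j}\geq\frac12.\qedhere
\]
\end{proof}

\subsection{Crystallographic phase retrieval}

\begin{cor}\label{cor:random}
Fix $0<\theta<1/2$, and put each element of $G$ in $S$ independently with probability $\theta$. The first conclusion of Theorem \ref{thm:fourier} holds with probability tending to $1$ as $m\to\infty$, uniformly over abelian groups of order $m$.
\end{cor}

\begin{proof}
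There are at most $m^{\log_2m}$ subgroups. Fix one, $H\neq\{0\}$. By Hoeffding's inequality, the following holds outside an event of probability $O(me^{-c\sqrt m})$, where $c>0$ only depends on $\theta$. If $|H|>\sqrt m$, every coset contains between $1$ and $|H|/2$ points of $S$. If $|H|\leq\sqrt m$, then $|S+H|-|S|\geq|H|$, because this quantity is a sum of $m/|H|$ independent variables in $[0,|H|]$, with total mean at least $\theta(1-\theta)m$. In both cases, the conditions on $H$ are satisfied. The case $H=G$ gives $m\geq2n$.

Finally, any $g\neq0$ is the difference of at least $m/3$ disjoint pairs. So $S-S=G$ with probability at least $1-m(1-\theta^2)^{m/3}$.
\end{proof}

In $\Z_p$, with $p$ an odd prime, the hypothesis of Bendory and Edidin reads $|S-S|>2|S|$. By Vosper's theorem \cite{vosper}, it means that $|S|<p/2$ and $S$ is not an arithmetic progression.

\begin{thm}\label{thm:prime}
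Let $p$ be prime, and let $S\subset\Z_p$ satisfy $|S-S|>2|S|$. Let $\mathbb K$ be $\R$ or $\C$. Almost every $x\in\mathbb K^S$ is determined by $|\hat x|$, up to the trivial ambiguities, among all $\mathbb K$-valued signals with at most $|S|$ non-zero entries.
\end{thm}

The hypothesis forces $3\leq n<p/2$, so the complex case follows from Theorem \ref{thm:fourier}. The real case is proved in Appendix \ref{s:real}.

\appendix

\section{Technical lemmas for Section \ref{s:main}\label{s:lemmas}}

A generic $\omega\in V^*$ is a smooth point, lies in the projection of $\mathcal E$, and gives its generic dimension to each of the finitely many spaces which we build below from $X$ and $X'$. In particular, along any holomorphic curve $\omega(s)$ in $V^*$ with $\omega(0)=\omega$, a vector of $X$ extends to a holomorphic family $z(s)\in X_{\omega(s)}$. The same holds for $X(J)$, for any $J$.

We also use a \emph{conjugation symmetry}. The variety $V^*$ is invariant under conjugation, and $X_{\bar\omega}=\overline{X'_\omega}$. So these generic dimensions are unchanged when $X$ and $X'$ are exchanged. For instance, $r_X=r_{X'}$.

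\subsection{Proof of Lemma \ref{lem:contact}}

The bundle $\mathcal E$ has dimension $2n+m-(2n-1)=m+1$. By \eqref{eq:stress}, its fiber over $\omega$ is $(X\times X')\cap O$, of dimension $2k$. So $V^*$ has codimension $2k-1$.

Let $z\in X$ and $z'\in X'$. Differentiating $B_{\omega(s)}(z(s),z')=0$ gives $\scal{\dot\omega}{zz'}=0$. So $W$ is contained in the normal space of $V^*$. On the other hand, for $(y,y')$ in the fiber, the map $(h,h')\mapsto hy'+yh'$ has kernel $\C(y,-y')$, by \eqref{eq:rigid}. So $yX'+y'X\subset W$ has dimension $2k-1$, and the three spaces coincide.

In particular, the products $zz'$ are dense in $W$, so $W\subset V$. A generic point of $V$ belongs to such a $W$. Hence each of $V$ and $V^*$ is the closure of the union of the normal spaces of the other. It follows that one is a product of subvarieties of $\C^I$ and $\C^{I^c}$ if and only if the other is. By comparing dimensions, an irreducible variety is such a product if and only if its generic tangent space splits along $I$. So $T$ and $W$ have the same components.\qed

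\subsection{Proof of Lemma \ref{lem:criterion}}

The pairs with $\dim T(z,z')<2n-1$ are mapped into a proper subvariety of $V$, by Sard's theorem. So, for almost every $y$, the point $|y|^2$ is smooth in $V$, and every $z\in L$ with $|z|=|y|$ satisfies
\[
T(z,\bar z)=T(y,\bar y),
\]
both being the tangent space at this point. For almost every $y$, we can also find a generic $\omega$ in $T(y,\bar y)^\perp$. This space is invariant under conjugation, so we can take $\omega$ real. Then $X'=\overline X$ and, by \eqref{eq:stress}, all the competitors $z$ belong to $X$.

If $k=1$, they are multiples of $y$. If $k=2$ and $L=\overline L$, then $X=X'=\Span(y,\bar y)$, and $y^2,y\bar y,\bar y^2$ form a basis of $W$. For $z=ay+b\bar y$, the equality $z\bar z=y\bar y$ gives $a\bar b=0$. In both cases, $y$ is determined.

Now let $k\geq2$. Consider the smooth map
\[
\Phi:\PP X\to\Delta=\Big\{w\in W\cap\R^m:\sum w_i=1\Big\},\qquad\Phi([z])=\frac{|z|^2}{\|z\|^2}.
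\]
The source is compact, the target is an affine space, and both have real dimension $2k-2$. So $\Phi$ has degree $0$ modulo $2$. By the first paragraph, $\Phi([y])$ is a regular value, so it has an even number of preimages. If $A$ is not self-conjugate, $y$ is not determined.

If $L=\overline L$ and $k\geq3$, conjugation acts on $\PP X$ and preserves $\Phi$. Its fixed set $F$ has dimension $k-1$, so $\Phi(F)$ has codimension at least $2$, and $\Delta\setminus\Phi(F)$ is connected. This set contains $\Phi([y])$, because $\dim T(z,z)\leq n$ for real $z$. Above it, $\Phi$ induces a proper map on the quotient manifold by conjugation. This map is not surjective, so its degree is again $0$ modulo $2$. The number of pairs of twin solutions is even, and $y$ is not determined.\qed

\subsection{Proof of Lemma \ref{lem:uniform}}

Fix $(y,y')\in(X\times X')\cap O$. Since $yX'+y'X$ is the whole of $XX'$, this pair belongs to $O(X,X')$. We call a non-empty set $I$ \emph{tight} if $r_W(I)=2r_X(I)-1$. Equivalently, whenever $(h,h')\in X\times X'$ satisfies $h/y=h'/y'$ on $I$, this ratio is constant on $I$. So the union of two intersecting tight sets is tight. By Lemma \ref{lem:rank}(i), applied to the restrictions, the circuits of $W$ are tight.

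Suppose that $W$ is not uniform. It then has a circuit of rank less than $2k-1$, with at least two elements since $W$ has full support. Let $I$ be a maximal tight set which contains this circuit and has rank less than $2k-1$. We set
\[
J=I^c,\qquad d=k-r_X(I)=\dim X(J)=\dim X'(J)\geq1.
\]
Then $\dim W(J)=2d$, so $|J|\geq2$. We will prove that $\lambda_L(I)\leq1$, which contradicts $3$-connectivity. As $(y,-y')\notin X(J)\times X'(J)$, a dimension count gives
\begin{equation}\label{eq:WJ}
W(J)=y'X(J)\oplus yX'(J).
\end{equation}

\emph{First step: $W(J)$ is connected in $\C^J$.} Suppose that it splits along a partition $J=J_1\sqcup J_2$ into non-empty sets, with $W(J_2)\neq0$. Then $r_W(I\cup J_1)<2k-1$. By maximality of $I$, no circuit inside $I\cup J_1$ meets both $I$ and $J_1$. So $W|_{I\cup J_1}$ splits along $I$. It follows that $W|_{J_1}=W(J)|_{J_1}=W(J_1)$, which contradicts the connectedness of $W$.

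In particular, $W(J)$ has full support in $J$. By \eqref{eq:WJ} and $r_X=r_{X'}$, so does $X(J)$.

\emph{Second step: the space $Y=\{u\in\C^J:uX(J)\subset W(J)\}$ has dimension at most $d+1$.} It contains $X'|_J$, so it has full support. If $\dim Y\geq d+2$, then
\[
\dim YX(J)\leq2d<\dim Y+\dim X(J)-1.
\]
By Lemma \ref{lem:rank}(ii), $YX(J)$ splits along a non-empty proper subset $J_1$ of $J$. Hence $1_{J_1}X'X(J)\subset W$. By conjugation symmetry, $1_{J_1}XX'(J)\subset W$ too. By \eqref{eq:WJ}, $W(J)$ splits along $J_1$, which contradicts the first step.

\emph{Third step.} Let
\[
Z=\{u'\in L':B_\omega(u,u')=0\text{ for all }u\in L(J)\}.
\]
The form $B_\omega$ is non-degenerate on $(L/X)\times(L'/X')$, so $\dim Z=n-\dim L(J)+d$. Take $u'\in Z$, $z\in X(J)$ and $\alpha\in W^\perp$. By Lemma \ref{lem:contact}, $\alpha$ is the velocity of a curve $\omega(s)$ in $V^*$. We extend $z$ to $z(s)\in X_{\omega(s)}(J)$, and differentiate $B_{\omega(s)}(z(s),u')=0$:
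\[
\scal{\alpha}{zu'}=-B_\omega(\dot z,u')=0,\qquad\text{because }\dot z\in L(J).
\]
This holds for all $\alpha$, so $zu'\in W(J)$. We have shown that $Z|_J\subset Y$. The vectors of $Z$ which vanish on $J$ belong to $L'(I)$. Therefore
\[
n-\dim L(J)+d\leq(d+1)+\dim L(I),
\]
which is the inequality $\lambda_L(I)\leq1$.\qed

\subsection{Proof of Lemma \ref{lem:curve}}

For a vector $\xi$ with distinct entries, let $\Pol_j=\Span(1,\xi,\dots,\xi^{j-1})$.

\emph{First step: $X=f\Pol_k$ and $X'=f'\Pol_k$, for some such $\xi\in\C^m$ and some vectors $f,f'$ with no zero entry.} This is a variant of Castelnuovo's lemma and of the Vosper theorem of \cite{mz}.

We first restrict all spaces to a set of $2k+1$ coordinates. As $W$ is uniform, the restriction is injective on $W$, hence on $X$ and $X'$. The space $W^\perp$ is now uniform of dimension $2$, so it is spanned by $\alpha$ and $\alpha\xi$, where $\alpha$ has no zero entry and $\xi$ has distinct entries. Since $\alpha(X+\xi X)\perp X'$, we have $\dim(X+\xi X)\leq k+1$. So the requirement $\xi z\in X$ imposes at most one linear condition on $z\in X$. Imposing it $k-1$ times, we find $f\neq0$ with $f\Pol_k\subset X$.

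If $f$ had at most $k$ non-zero entries, $X$ would contain a coordinate vector, and so would $W$, which is impossible. So $f\Pol_k$ has dimension $k$, and equals $X$. As $X$ has full support, $f$ has no zero entry. The same argument applies to $X'$, with the same $\xi$.

We return to all $m$ coordinates, seen as points of the dual projective spaces of $X$ and $X'$. We have shown that any $2k+1$ of them are distinct points of a rational normal curve in each space, and are matched by an isomorphism of the two curves. Such a curve is determined by $k+2\leq2k$ of its points, and the isomorphism by three. Fixing $2k$ coordinates and varying the last one proves the claim.

We divide $L$ by $f$ and $L'$ by $f'$, and multiply the points of $V^*$ by $ff'$. We now have $X=X'=\Pol_k$ and $W=\Pol_{2k-1}$. To prove that $A$ is self-conjugate, it suffices to show that $L=L'$ after this rescaling.

\emph{Second step: a second derivative.} For $\beta\in\Pol_k^\perp$, let $g(\beta)\in L/X$ be defined by $B_\omega(g(\beta),u')=\scal{\beta}{u'}$ for all $u'\in L'$. The bilinear form
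\[
Q(\beta,\gamma)=\scal{\gamma}{g(\beta)},\qquad\beta,\gamma\in\Pol_k^\perp,
\]
has left kernel $L'^\perp$ and, since $g$ is onto, right kernel $L^\perp$.

Let $\omega(s)$ be a curve in $V^*$ with velocity $\alpha\in W^\perp$, and let $z(s)\in X_{\omega(s)}$. The first derivative of $B_{\omega(s)}(z(s),\cdot)=0$ gives $\dot z=-g(\alpha z)$ modulo $X$. The second derivative, evaluated at $z'\in X'$, gives $\scal{\ddot\omega}{zz'}+2\scal{\alpha}{\dot zz'}=0$. Hence
\begin{equation}\label{eq:second}
2Q(\alpha z,\alpha z')=\scal{\ddot\omega}{zz'}\qquad\text{for all }z,z'\in\Pol_k.
\end{equation}
For fixed $\alpha$, the left-hand side thus only depends on the product $zz'$.

\emph{Third step.} By Lagrange interpolation, $\Pol_j^\perp=\nu\Pol_{m-j}$, where $\nu_i=\prod_{l\neq i}(\xi_i-\xi_l)^{-1}$. We define a linear form $\Lambda$, on polynomials in $(s,t)$ of degree at most $m-k-1$ in each variable, by
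\[
\Lambda(s^it^j)=Q(\nu\xi^i,\nu\xi^j).
\]
The vectors $\alpha\in W^\perp$ are the $\nu a(\xi)$, with $\deg a\leq e=m-2k$. The products $a(s)a(t)$ span the space $\Sigma_e$ of symmetric polynomials of degree at most $e$ in each variable. Comparing $(z,z')=(\xi^{i+1},\xi^j)$ with $(\xi^i,\xi^{j+1})$ in \eqref{eq:second}, we get
\begin{equation}\label{eq:vanish}
\Lambda\big((s-t)s^it^j\,\Sigma_e\big)=0,\qquad0\leq i,j\leq k-2.
\end{equation}

If $k=2$, this says that $\Lambda$ vanishes on all antisymmetric polynomials. So $Q$ is symmetric, its two kernels coincide, and $L=L'$.

Let $k\geq3$. The products of $\Sigma_e$ with $1$, $s+t$ and $st$ span $\Sigma_{e+1}$, and its products with $s-t$ are the antisymmetric polynomials of degree at most $e+1$ in each variable. Multiplying by monomials, we see that the spaces $s^it^j\Sigma_e$ in \eqref{eq:vanish} span all polynomials of degree at most $m-k-2$ in each variable. So $\Lambda$ vanishes on all multiples of $s-t$. This means that the matrix of $Q$ is a square Hankel matrix. In particular, $L=L'$.

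By Sylvester's theorem on binary forms \cite[Section 1.3]{ik}, the kernel of a square Hankel matrix, seen as a space of polynomials, is spanned by $q,sq,\dots,s^{l-1}q$, for some polynomial $q$, where $l$ is its dimension. Thus $L^\perp=\nu q(\xi)\Pol_{m-n}$. As $L$ is connected, $q(\xi)$ has no zero entry. So $L=L'=q(\xi)^{-1}\Pol_n$, and $\dim LL'\leq2n-1$.\qed

\section{Proof of Theorem \ref{thm:prime} for real signals\label{s:real}}

Recall that $3\leq n<p/2$. For $x\in\C^S$, let $\check x(g)=x(-g)$ and $\mu(x)=x*\check x$. The Fourier transform of $\mu(x)$ is $\hat x(\chi)\hat x(\bar\chi)$, which is $|\hat x|^2$ when $x$ is real. We use Chebotarev's theorem \cite{tao}: if $x\neq0$ has at most $n$ non-zero entries, $\hat x$ has at most $n-1$ zeros.

As $2(n-1)<p$, the quadrics which define $\mu$ have no common zero other than the origin. So $V_S=\mu(\C^S)$ is a closed cone of dimension $n$, the map $\mu:\PP^{n-1}\to\PP V_S$ is a finite morphism defined over $\Q$, and
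\begin{equation}\label{eq:degree}
\deg\mu\cdot\deg V_S=2^{n-1}.
\end{equation}
The span of $V_S$ is the space of even functions supported in $S-S$, whose dimension is at least $n+1$.

\begin{lem}\label{lem:galois}
The degree of $\mu$ is $1$, $2$, $2^{n-2}$ or $2^{n-1}$.
\end{lem}

\begin{proof}
We identify the group algebra $\F_p[\Z_p]$ with $\F_p[u]/(u^p)$, by sending the generator to $(1+u)/(1-u)$. The reflection becomes $u\mapsto-u$. We write $x\in\F_p^S$ as $\sum_ac_au^a$. If $c_0=\dots=c_{n-1}=0$, then $\sum_sx(s)s^j=0$ for all $j<n$, so $x=0$. Hence $c_0,\dots,c_{n-1}$ are coordinates on $\F_p^S$, and the other $c_a$ are linear combinations of them. For $0\leq j<n$, the coefficient of $u^{2j}$ in $\mu(x)$ is
\[
q_j=\sum_{a+b=2j}(-1)^bc_ac_b.
\]
We lift $c_0,\dots,c_{n-1}$ to integer linear forms in $x$, and $q_0,\dots,q_{n-1}$ to integer linear forms in $\mu(x)$.

Let $\epsilon=p^{1/(2n)}$, and let $R=\Z_{(p)}[\epsilon]$, a discrete valuation ring with residue field $\F_p$. We substitute $\epsilon^{-i}c_i$ for $c_i$ ($i<n$), and multiply $q_j$ by $\epsilon^{2j}$. A monomial $c_ic_l$ of $q_j$ is multiplied by $\epsilon^{2j-i-l}$. The terms which come from some $c_a$ with $a\geq n$ become multiples of $\epsilon$. So do the terms whose coefficient was divisible by $p$, because $i+l<2n$. We obtain $n$ quadrics over $R$, whose reduction is the map
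\[
F(u)\mapsto F(u)F(-u),\qquad\deg F<n.
\]
This reduction has no base point. So the quadrics define a finite flat morphism $q:\PP_R^{n-1}\to\PP_R^{n-1}$ of degree $2^{n-1}$, which factors through $\mu$ over $\Q(\epsilon)$.

The generic fiber of the reduction consists of the $2^{n-1}$ distinct polynomials $\prod_{j=1}^{n-1}(u-\eta_j\rho_j)$, with $\eta\in\{\pm1\}^{n-1}$. Its Galois group acts by all sign changes and permutations of the roots $\rho_j$. Since this fiber is \'etale, the Galois group of $q$ over $\Q(\epsilon)$ has a subgroup, the decomposition group at $\epsilon$, which acts in the same way on the generic fiber of $q$.

The fibers of $\mu$ form a Galois-invariant partition of the generic fiber of $q$, into sets of size $\deg\mu$. These sets are therefore the cosets of a subgroup of $\{\pm1\}^{n-1}$ which is invariant under permutations. If such a subgroup contains a non-constant vector, it contains all vectors with an even number of minus signs. So its order is $1$, $2$, $2^{n-2}$ or $2^{n-1}$.
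\end{proof}

\begin{lem}\label{lem:small}
We have $\deg\mu<2^{n-2}$.
\end{lem}

\begin{proof}
Let $x$ be generic. The tangent space of $V_S$ at $\mu(x)$ is smaller than the span of $V_S$. So there is an even function $\omega$, orthogonal to this tangent space, for which the quadratic form
\[
\scal{\omega}{\mu(z)}=\sum_{s,s'\in S}\omega(s-s')z(s)z(s')
\]
is not zero. Its kernel $X$ contains every preimage of $\mu(x)$. By B\'ezout's theorem in $\PP X$, $\deg\mu\leq2^{\dim X-1}$. If $\deg\mu\geq2^{n-2}$, the form has rank one. Its diagonal is constant, so it is a multiple of $(\sum_s\pm z(s))^2$. Then $x\in X$ gives $\sum_s\pm x(s)=0$, which is false for generic $x$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $\phi:\Q^S\to\Q^{S'}$ be a linear bijection such that $\mu(\phi x)=c\,\mu(x)$ for a constant $c\neq0$. Then $\phi$ is a multiple of a translation, possibly composed with the reflection.
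\end{lem}

\begin{proof}
By unique factorization, for each $\chi$, the linear form $\widehat{\phi x}(\chi)$ is a multiple of $\hat x(\chi)$ or of $\hat x(\bar\chi)$. The non-trivial characters are Galois conjugate and $\phi$ is rational, so the same alternative holds for all of them. After composing with the reflection if necessary, $\phi$ is thus the convolution by a function $h$. Any $g$ in the support of $h$ satisfies $g+S=S'$, so there is only one such $g$.
\end{proof}

We now conclude. Let $|S'|=n$. Unless $V_S\subset V_{S'}$, almost every real $x$ has no competitor supported in $S'$. So we assume this inclusion, which is an equality by dimension. Then $S'-S'=S-S$, so the lemmas apply to $S'$ as well. By \eqref{eq:degree}, the two maps $\mu$ have the same degree. By Lemmas \ref{lem:galois} and \ref{lem:small}, it is $1$ or $2$.

If it is $1$, both maps are normalizations of $\PP V_S$. They differ by an isomorphism of projective spaces over $\Q$, and $S'=g\pm S$ by Lemma \ref{lem:linear}. A trivial ambiguity brings any competitor back to $\C^S$, where the only preimages of a generic $\mu(x)$ are $\pm x$.

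If it is $2$, then $n\geq4$. The space $\PP^{n-1}$ is the normalization of $\PP V_S$ in a quadratic extension of its function field. So it has an involution $\tau$, defined over $\Q$, such that $\PP^{n-1}/\tau$ is the normalization of $\PP V_S$. By Lemma \ref{lem:linear}, after a translation, $S=-S$ and $\tau x=\check x$. The preimages of a generic $\mu(x)$ in $\C^S$ are $\pm x$ and $\pm\check x$. In the same way, we can assume $S'=-S'$. It remains to prove that $S'=S$.

The fixed points of $\tau$ are the even signals and the odd signals. Both sets have codimension at least $2$, so they form the singular locus of $\PP^{n-1}/\tau$. The union of their images under $\mu$ thus only depends on $V_S$. Odd signals have a zero Fourier coefficient at the trivial character $\chi_0$, and generic even signals do not. So, if $E$ and $E'$ are the Fourier transforms of the spaces of even signals supported in $S$ and $S'$, the square of a generic element of $E$ is the square of an element of $E'$. As $\dim E=\dim E'$, we get $E'=\eta E$ for a sign vector $\eta$, which we normalize by $\eta(\chi_0)=1$.

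The spaces of even signals are defined over $\Q$. By Galois conjugation, $E'=\eta_aE$ for all $a\in\F_p^*$, where $\eta_a(\chi)=\eta(\chi^a)$. Fix $s\in S\setminus\{0\}$, and let $x=\delta_s+\delta_{-s}$, whose Fourier transform has no zero. The two vectors $(1\pm\eta\eta_a)\hat x$ belong to $E$ and have disjoint supports. By Chebotarev's theorem, one of them vanishes, so $\eta_a=\eta$. Thus $\eta$ is constant on the non-trivial characters. If this constant were $-1$, then $\eta\hat x$ would be the Fourier transform of $4/p-x$, which has more than $n$ non-zero entries. So $\eta=1$, $E'=E$ and $S'=S$.\qed

\end{document}
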